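\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\nul}{\operatorname{null}}
\newcommand{\sgn}{\operatorname{sgn}}

\title[Spheres without simple closed geodesics of bounded index]{Riemannian spheres without simple closed geodesics of bounded length or Morse index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\ge3$ and every $N$, we construct a smooth Riemannian metric on $S^n$ which has no simple closed geodesic of length at most $N$ and none of Morse index at most $N$. Its distance function and volume are as close as we wish to those of the round sphere. Hence neither the Morse-theoretic nor the quantitative form of the Lusternik--Schnirelmann theorem holds in any dimension above two.
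\end{abstract}

\maketitle

\section{Introduction}

The starting point of this paper is the three geodesics theorem of Lusternik and Schnirelmann \cite{LS}, whose proof was completed by Ballmann \cite{Ba} and Grayson \cite{Gr}.

\begin{thm}
Every Riemannian metric on $S^2$ has at least three simple closed geodesics.
\end{thm}

These geodesics come from min-max, and both their indices and their lengths are controlled. Ko \cite{Ko} proved that for a bumpy metric they can be chosen with Morse indices $1$, $2$ and $3$, and that for an arbitrary metric they can be chosen with indices at most $1$, $2$ and $3$ (see also \cite{DMMS}). He also proved strong Morse inequalities for simple closed geodesics on orientable surfaces. Liokumovich, Nabutovsky and Rotman \cite{LNR} found three simple closed geodesics of length at most $20$ times the diameter.

In higher dimensions the existence of closed geodesics is well understood. The Birkhoff--Lyusternik--Fet min-max \cite{LF} gives one of index at most $n-1$ on every Riemannian $S^n$, and it was recently shown that there are always infinitely many \cite{O}. Much less is known about embeddedness. Ballmann, Thorbergsson and Ziller \cite{BTZ} obtained short simple closed geodesics on $\frac14$-pinched spheres. Rademacher \cite{Ra} showed that for a generic metric in dimension $n\ge3$ all closed geodesics are simple. Whether every metric on $S^n$, $n\geq 3$, has even one simple closed geodesic is an open problem.

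It is natural to attack this problem as on $S^2$, by a min-max over families of simple curves. Such an argument would produce a simple closed geodesic whose index is bounded by the number of parameters. We show that there need not be any such geodesic, however many parameters are used.

\begin{thm}\label{main}
Let $n\ge3$, $N\in\mathbb N$ and $\varepsilon>0$. There is a smooth Riemannian metric $g$ on $S^n$ such that
\begin{enumerate}[label=(\roman*)]
\item every closed geodesic of Morse index at most $N$ has a self-intersection;
\item every closed geodesic of length at most $N$ has a self-intersection;
\item the distance function and the volume of $g$ differ from those of the unit round sphere by less than $\varepsilon$.
\end{enumerate}
\end{thm}

Here a closed geodesic has a self-intersection if its image is not an embedded circle. So iterates of simple closed geodesics are excluded as well. The following is immediate.

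\begin{cor}
For $n\ge3$, the theorems of \cite{Ko} and \cite{LNR} have no analogue on $S^n$. There is no function of the dimension, the diameter and the volume such that every metric has a simple closed geodesic whose index, or whose length, is bounded by that function. This remains so in every Gromov--Hausdorff neighborhood of the round sphere.
\end{cor}

\begin{rmk}
Theorem \ref{main} does not settle the open problem above. Our metrics may have simple closed geodesics of large length and index, and we do not obtain a smooth limit as $N\to\infty$.
\end{rmk}

The difficulty is that Morse theory forces closed geodesics to exist. If one pinches two points of a closed geodesic together, or sends it around a small cone, one normally creates new short simple closed geodesics.

The main new idea is a local modification that avoids this. It is a thin wire, placed at an oblique angle across the geodesic. In Kaluza--Klein form its cross-section is a planar magnetic lens. The lens contains a cone of angle $\pi$, which reverses all rays, and a weak magnetic field, which turns them back by slightly less than $\pi$. Exactly one ray of a parallel beam leaves the lens undeflected, and we arrange that this ray makes a loop. The other rays are scattered through large angles. However, momentum along the wire is conserved, so they leave along a cone of directions, as in Keller's law of edge diffraction \cite{Ke}. For a generic direction of the wire the scattered rays cannot close up in bounded time.

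The only new closed geodesics of bounded length are then close to iterates of the original one. They are longer and have more conjugate points, which allows an induction. The induction starts from Morse's ellipsoid \cite{M}, and it uses standard perturbation arguments from the theory of bumpy metrics \cite{Ab,An,KT}.

The paper is organized as follows. In Section 2 we set up the induction. In Section 3 we construct the lens, and in Section 4 we turn it into a wire of finite length. In Section 5 we concentrate one unit of Morse index at a point, and in Section 6 we insert the wire there. Theorem \ref{main} is proved in Section 7. The Appendix contains the genericity lemma.

\section{Admissible metrics}

Geodesics have unit speed. We identify closed geodesics which differ by a shift or a reversal of the parameter. We write $|c|$ for the length of $c$ and $c^q$ for its $q$-th iterate. The index form on normal fields is
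\[
Q_c(V)=\int |V'|^2-\langle \mathcal R V,V\rangle\,dt ,
\]
where $\mathcal R$ is the Jacobi operator. If $B$ is a field of symmetric endomorphisms of the normal bundle, $Q_c+B$ denotes the form $Q_c(V)+\int\langle BV,V\rangle\,dt$.

A compact geodesic arc is \emph{unstable} if $Q_c(V)<0$ for some $V$ supported in its interior. Arcs of a closed geodesic are called disjoint if their parameter intervals are disjoint.

\begin{defn}
Let $b\ge3$ be an integer. A closed geodesic is \emph{$b$-large} if it has length greater than $b$ and contains $b$ disjoint unstable arcs. Otherwise it is \emph{$b$-small}.

A simple closed geodesic $\gamma$ is \emph{$b$-reducible} if $2|\gamma|>b$ and there is a smooth field $B\ge0$ along $\gamma$ such that
\begin{enumerate}[label=(R\arabic*)]
\item $\ind(Q_\gamma+B)+\nul(Q_\gamma+B)<\ind Q_\gamma$;
\item there are normal fields $V_1,\dots,V_b$ along $\gamma^2$, supported in disjoint arcs, with $Q_{\gamma^2}(V_k)<0$ and $BV_k=0$.
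\end{enumerate}

A metric is \emph{$b$-admissible} if
\begin{enumerate}[label=(A\arabic*)]
\item there is $T$ such that every geodesic arc of length $T$ is unstable;
\item every $b$-small closed geodesic is nondegenerate;
\item every $b$-small simple closed geodesic is $b$-reducible.
\end{enumerate}
\end{defn}

A $b$-large geodesic has index at least $b$, and its iterates are $b$-large. If $\gamma$ is $b$-reducible, then $\gamma^q$ is $b$-large for all $q\ge2$.

By (A1), $b$-small closed geodesics have bounded length. Largeness is an open condition, so they form a compact set. By (A2) they are finite in number. We write $\Gamma(g)$ for the set of prime ones.

Conditions (A1), (R1) and (R2) are open, and nondegenerate closed geodesics have unique continuations. Compactness therefore gives the following.

\begin{lem}\label{open}
Let $g$ be $b$-admissible. If $g'$ is sufficiently $C^\infty$-close to $g$ and $g'-g$ vanishes to first order along $\Gamma(g)$, then $g'$ is $b$-admissible and $\Gamma(g')\subset\Gamma(g)$.
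\end{lem}

The next lemma starts the induction. The description of the short geodesics is due to Morse \cite{M}.

\begin{lem}\label{ellipsoid}
If $a_0,\dots,a_n$ are distinct and close to $1$, the ellipsoid $\sum x_k^2/a_k^2=1$ is $3$-admissible.
\end{lem}

\begin{proof}
The curvature is close to $1$. Hence (A1) holds, and closed geodesics of length at least $3.9\pi$ are $3$-large. By compactness, every shorter closed geodesic $\gamma$ has length close to $2\pi$.

The coordinates of $\gamma$ satisfy $x_k''+a_k^{-2}\kappa(t)x_k=0$ for one function $\kappa$ close to $1$. The periodic problem $-y''=\mu\kappa y$ has exactly two eigenvalues $\mu$ in $(\frac12,2)$. So only two coordinates $x_i,x_j$ are nonzero, and $\gamma$ is a principal ellipse.

The index form of $\gamma$ is the direct sum of the forms $\int y'^2-a_k^{-2}\kappa y^2$ with $k\ne i,j$. Each is nondegenerate, since $a_k\neq a_i,a_j$, and each has positive index. There are $n-1\ge2$ summands. Let $e$ be the coordinate direction of one of them and put $B=2(I-e\otimes e)$. Then $B$ makes the other summands positive definite, which gives (R1). For (R2), take multiples of $e$ on three disjoint arcs of $\gamma^2$ of length $1.2\pi$.
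\end{proof}

\begin{lem}\label{next}
Suppose that $g$ is $b$-admissible and that no member of $\Gamma(g)$ is simple. Then there are $(b+1)$-admissible metrics arbitrarily $C^\infty$-close to $g$.
\end{lem}

\begin{proof}
On each $c\in\Gamma(g)$ choose a short arc met by no other part of $\Gamma(g)$. In Fermi coordinates $(t,y)$ multiply $g$ by $1+a\kappa|y|^2$, where $\kappa\ge0$ is a cutoff function near this arc. The index form of $c^q$ becomes $Q_{c^q}+a\kappa I$. The added term is positive definite on any kernel, so this form is degenerate only for a discrete set of values of $a$. Choose a small $a$ for which all iterates of all members of $\Gamma(g)$ are nondegenerate. Then use Lemma \ref{generic} to make all other prime closed geodesics nondegenerate.

By Lemma \ref{open}, these other prime closed geodesics are $b$-large. Their higher iterates are $2b$-large. So (A1) and (A2) hold with $b+1$.

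It remains to show that a $b$-large simple closed geodesic $\gamma$ is $(b+1)$-reducible. Let $I_1,\dots,I_b$ be disjoint unstable arcs, and let $I'$ be an unstable arc in the interior of $I_b$. Put $B=a\kappa I$, where now $\kappa\geq0$ is positive exactly in the interior of $I_b$. For large $a$, the index plus nullity of $Q_\gamma+B$ is at most the Dirichlet index plus nullity of the complement of $I_b$. By strict monotonicity of Dirichlet eigenvalues, this is at most the Dirichlet index of the complement of $I'$. That index is less than $\ind Q_\gamma$, because $I'$ is unstable. This proves (R1). The arcs $I_1,\dots,I_{b-1}$ lift to $2(b-1)\ge b+1$ arcs of $\gamma^2$, which proves (R2).
\end{proof}

Sections 3--6 are devoted to the inductive step.

\begin{prop}\label{step}
Let $g$ be $b$-admissible and let $\gamma\in\Gamma(g)$ be simple. Then there is a $b$-admissible metric $g'$ such that $\Gamma(g')$ has fewer simple members than $\Gamma(g)$. Its distance function and volume can be taken arbitrarily close to those of $g$.
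\end{prop}

\section{A magnetic lens}

\subsection{Lenses and their geodesics}
Write $\R^n=\R^2\times\R^{n-2}$. On $\R^2$ we use coordinates $(x,y)$ and polar coordinates $(s,\theta)$. On $\R^{n-2}$ we use $z=(z_1,z')$. Fix $m\in(0,\frac1{10})$.

A \emph{lens} consists of a metric $h=w(s)^2ds^2+s^2d\theta^2$, a $1$-form $\alpha$ and a function $\sigma(s)>0$ on $\R^2$. We require that $w=1$ and $\sigma$ is constant near the origin, and that $w=1$, $\alpha=0$, $\sigma=m^2$ for $s\ge1$. It defines the metric
\begin{equation}\label{KK}
h+\sigma^{-1}(m\,dz_1+\alpha)^2+|dz'|^2
\end{equation}
on $\R^n$, which is Euclidean for $s\ge1$.

Let $\xi$ and $p=(p_1,p')$ be the momenta dual to $(x,y)$ and $z$, and put $\lambda=p_1/m$. The Hamiltonian is given by
\[
2H=|\xi-\lambda\alpha|_h^2+\lambda^2\sigma+|p'|^2 .
\]
Define $\beta$ by $d\alpha=-\beta\,dA_h$. Let $v$ be the planar velocity, and $v^\perp$ its rotation by $+\pi/2$. Along a geodesic $p$ is constant, and
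\begin{equation}\label{motion}
\nabla_t v=\lambda\beta v^\perp-\tfrac12\lambda^2\nabla\sigma,\qquad m\dot z_1=\lambda\sigma-\alpha(v).
\end{equation}

Our lenses will satisfy, for a constant $C_0$ and a small $\eta>0$,
\begin{equation}\label{bounds}
1\le w\le2,\quad C_0^{-1}\le\sigma\le m^2,\quad|\alpha|_h\le C_0,\quad s\sigma'+4s^2\beta^2\le\eta m^2 .
\end{equation}
For $\tau\in[0,1]$, the \emph{$\tau$-lens} has the data $w_\tau=1+\tau(w-1)$, $\tau\alpha$ and $\sigma_\tau=m^2+\tau(\sigma-m^2)$.

\begin{lem}\label{escape}
Assume \eqref{bounds}. Along a geodesic of the $\tau$-lens we have $|v|^2\ge1-|p|^2$. The function $F=s\,w_\tau\dot s$ satisfies $|F|\le s$ and
\[
\dot F\ge\tfrac14|v|^2-\tfrac12\eta p_1^2 .
\]
\end{lem}

\begin{proof}
The first claim follows from $2H=1$ and $\sigma_\tau\le m^2$. Also $|F|\le s|v|\le s$. The magnetic field of the $\tau$-lens is $\tau\beta w/w_\tau$. So the radial component of \eqref{motion} gives
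\[
w_\tau\dot F=|v|^2-\lambda\tau ws\beta\,(s\dot\theta)-\tfrac12\lambda^2\tau s\sigma'\ge\tfrac12|v|^2-\tfrac12\lambda^2\tau(4s^2\beta^2+s\sigma').
\]
Now use \eqref{bounds}.
\end{proof}

A \emph{ray} is a geodesic of \eqref{KK} with $p=(m,0)$, so that $\lambda=1$. By Lemma \ref{escape}, $s$ has a single minimum along a ray and tends to infinity at both ends. Consider the ray whose projection comes in along the horizontal line of height $y$, in the direction of increasing $x$. Let $\chi(y)\in\R/2\pi\mathbb Z$ be the angle of its outgoing planar direction.

\begin{prop}\label{lens}
There are arbitrarily small $m$, each with a constant $C_0$, such that for every $\eta\in(0,1)$ there is a lens satisfying \eqref{bounds} and the following.
\begin{enumerate}[label=(\roman*)]
\item For some $s_0<1$ we have $\alpha=0$, $\sigma=m^2$ and $w>1$ on $\{s_0\le s<1\}$.
\item $\chi$ has exactly one zero $y_*$ in $(-1,1)$, and $\chi'(y_*)\ne0$.
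\item The ray with $y=y_*$ has a self-intersection in $\R^n$. After a translation in $z$, its incoming and outgoing lines both pass within distance $10m$ of the origin.
\end{enumerate}
\end{prop}

We will also use Clairaut's formula. If a geodesic comes in at height $y$ and meets only points where $\alpha=0$ and $\sigma=m^2$, its deflection is
\begin{equation}\label{edge}
-2\sgn(y)\int_0^{\pi/2}\Big(w\Big(\frac{|y|}{\sin\vartheta}\Big)-1\Big)\,d\vartheta .
\end{equation}
In particular, geodesics near the edge of the lens are bent toward the axis.

\subsection{The construction}
We build the lens on a large disc and rescale $\R^n$ at the end. The conditions \eqref{bounds} are scale invariant. Let $\epsilon>0$ be small, and put
\[
m=\epsilon^{3/4},\qquad r=2s,\qquad 4\epsilon^2\log R=\pi-\epsilon,\qquad R_1=4Re^{2/\eta}.
\]
The radius $R_2\ge R_1/\epsilon^2$ will be chosen last. The symbols $O$ and $o$ refer to $\epsilon\to0$ and are uniform in $\eta$ and $R_2$.

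\emph{The metric $h$.} Fix a smooth nonincreasing function $\omega$ which equals $1$ on $[0,\frac14]$, is positive on $[0,1)$, vanishes on $[1,\infty)$ and is convex on $[\frac12,\infty)$. Put $w=2-\omega(s/\epsilon)$ for $s\le R_2$. Let $w$ decrease strictly to $1$ on $[R_2,2R_2]$, and put $w=1$ afterwards.

We call $\{s\le\epsilon\}$ the \emph{tip}. On $\{\epsilon\le s\le R_2\}$ the metric $h$ is a flat cone of angle $\pi$. It has Euclidean coordinates, defined up to a common sign,
\[
X+iY=\pm re^{i(\theta-\theta_0)/2},\qquad\theta_0=\tfrac12(\pi+\epsilon).
\]

\emph{The form $\alpha$.} We take $\alpha=\alpha_1+\alpha_2+\Lambda\epsilon^2\alpha_3$, where $|\Lambda|\le\Lambda_0$. The constant $\Lambda_0$ will be fixed below, independently of $\epsilon$.
\begin{itemize}
\item $\alpha_1=\frac12\epsilon^2r\kappa(r)\,d\theta$. Here $\kappa$ is supported in $[5,2R]$, equals $1$ on $[6,R]$, and $\kappa$ and $r\kappa'$ are $O(1)$. The field of $\alpha_1$ is $-\epsilon^2/r$ on $[6,R]$ and is $O(\epsilon^2/r)$ everywhere.
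\item $\alpha_2=-\epsilon\Psi'(X)\rho(Y)\,dY$. Here $\Psi$ and $\rho$ are fixed even functions. The function $\Psi$ is supported in $\{1<|X|<3\}$ with $\Psi(2)=3$, and $\rho$ is supported in $(-1,1)$ and equals $1$ near $0$. The field of $\alpha_2$ is $\epsilon\Psi''(X)\rho(Y)$.
\item $\alpha_3$ vanishes near the origin and for $r\ge4$. The form $d\alpha_3$ has two parts. One is rotationally symmetric, is supported in $\{\epsilon/16\le s\le\epsilon/8\}$, has size $O(\epsilon^{-2})$ and has integral $1$. The other is a fixed form of integral $-1$ supported in the disc $\mathcal D=\{X^2+(Y-2)^2\le\frac14\}$.
\end{itemize}
The form $\alpha_1$ turns the rays back, $\alpha_2$ makes one of them cross itself in the plane, and $\alpha_3$ closes up the resulting loop in the $z_1$-direction.

\emph{The function $\sigma$.} We have $s\beta=O(\epsilon)$ for $r\le5$ and $s\beta=O(\epsilon^2)$ for $r\ge5$. Moreover $\beta=0$ for $\epsilon/4\le r\le1$. So we can choose $\sigma$ on $\{r\le4R\}$, independent of $\Lambda$, such that
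\begin{itemize}
\item $s\sigma'\le-4s^2\beta^2$, and $\sigma=\epsilon^2$ near $r=4R$;
\item $\sigma$ is constant for $s\le\epsilon/32$ and for $\epsilon/2\le r\le1/2$;
\item $s\sigma'=O(\epsilon^2)$ for $r\le5$, and $s\sigma'=O(\epsilon^4)$ for $5\le r\le4R$.
\end{itemize}
On $\{\frac12\le r\le5\}$ we also ask that $\sigma$ be $O(\epsilon^2)$ in $C^2$. Since $\log R=O(\epsilon^{-2})$, we have $\sigma=O(\epsilon^2)$ for $r\le4R$. For $s\ge\epsilon/4$ these bounds can be taken independent of $\Lambda_0$ once $\epsilon$ is small.

Finally, let $\sigma$ increase from $\epsilon^2$ to $m^2$ on $\{4R\le r\le R_1\}$, with $s\sigma'\le\eta m^2$, and put $\sigma=m^2$ afterwards. Then \eqref{bounds} holds with $C_0$ independent of $\eta$, and so does Proposition \ref{lens}(i).

\subsection{Proof of Proposition \ref{lens}}
We work with the projections of rays. Their geodesic curvature is $k=\beta/|v|+O(|\nabla\sigma|)$, where $|v|^2=1-\sigma$. Let $\vartheta$ be the angle from $\partial_s$ to $v$, and put
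\[
\psi=\theta+2\vartheta\pmod{2\pi},\qquad J=s\sin\vartheta .
\]
If $dl$ is arclength, then $k\,dl=d\vartheta+w^{-1}d\theta$. Hence
\begin{equation}\label{psi}
d\psi=wk\,dl+(2-w)\,d\vartheta .
\end{equation}
An incoming ray starts with $\psi=\pi$, and it ends with $\psi=\chi$. In the cone, its direction makes the angle $(\psi-\theta_0)/2$ with the $X$-axis, modulo $\pi$.

\emph{Step 1: the outer region.} If a ray meets the lens but not $\{r<R_1\}$, then $0<|\chi|\le\pi$ by \eqref{edge}. Consider a ray which meets $\{r<R_1\}$. Its part in $\{r\ge5\}$ consists of two \emph{legs}, on which $r$ is monotone. We estimate the change of $\psi$ along one leg.

The region $s\ge R_2$ contributes $O(R_1/R_2)=o(\epsilon)$. In the cone, \eqref{motion} gives $(r^2/2)''=1+O(\epsilon^2)$ for $5\le r\le4R$, and $(r^2/2)''=1+O(m^2)$ farther out. Let $t$ be the time from the inner end of the leg, where $r=r_0$. While $r\le4R$,
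\[
(1-O(\epsilon^2))(r_0^2+t^2)\le r^2\le(r_0+t)^2 .
\]
So the integral of $dt/r$ over $\{6\le r\le R\}$ is at most $\log R+O(1)$, and it equals $\log R+O(1)$ if $r_0=5$.

In the same way, the integral of $dt/r$ is $O(1)$ over $\{5\le r\le6\}$ and over $\{R\le r\le4R\}$. It is $O(1/\eta)$ over $\{4R\le r\le R_1\}$, where $k=O(\eta m^2/r)$. Since $m^2=o(\epsilon)$, formula \eqref{psi} shows that the change of $\psi$ along the leg lies between
\[
-2\epsilon^2\log R+o(\epsilon)=-\tfrac12(\pi-\epsilon)+o(\epsilon)\qquad\text{and}\qquad o(\epsilon).
\]
It takes the first value if $r_0=5$. Consequently a ray which meets $\{r<R_1\}$ but not $\{r<5\}$ has $\chi\in[\epsilon/2,\pi+o(1)]$.

\emph{Step 2: the inner region.} By Step 1, a ray which enters $\{r<5\}$ does so with $\psi=\theta_0+o(\epsilon)$. That is, it is parallel to the $X$-axis up to an angle $o(\epsilon)$.

The function $\Psi''$ has integral zero over $[1,3]$ and over $[-3,-1]$. So a piece of a ray in $\{r\le5\}$, outside the tip, which starts at an angle $a$ with the $X$-axis, changes $\psi$ by only $O(\epsilon|a|+\epsilon^2)$. Hence a ray which enters $\{r<5\}$ and misses the tip has $\chi=\epsilon+o(\epsilon)\neq0$.

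Suppose that the ray enters the tip with Clairaut constant $J$. Put
\[
D(u)=2\int_0^{\pi/2}\omega\Big(\frac u{\sin\vartheta}\Big)\,d\vartheta .
\]
Then $D$ is nonincreasing, $D(0)=\pi$, $D(\frac12)<\pi$, $D>0$ on $[0,1)$, $D(1)=0$, and $D$ is convex on $[\frac12,1]$.

If $|J|>\epsilon/4$, the ray is a geodesic of $h$ in the tip, and by \eqref{psi} it changes $\psi$ there by $-\sgn(J)D(|J|/\epsilon)$. If $|J|\le\epsilon/4$, the same holds modulo $2\pi$ with an error $O(\epsilon)$. Indeed, after rescaling the tip to unit size, the curvature of the ray is $O(\epsilon)$. In that case $D$ is bounded away from zero. So in all cases
\begin{equation}\label{chi}
\chi=\epsilon-\sgn(J)\,D+o(\epsilon)+O(\epsilon D),\qquad D=D(|J|/\epsilon),
\end{equation}
where we put $\sgn 0=1$. Therefore $\chi=0$ forces
\begin{equation}\label{zero}
J>0,\qquad D(J/\epsilon)=\epsilon+o(\epsilon),\qquad J/\epsilon\to1 .
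\end{equation}

\emph{Step 3: uniqueness.} On each leg the angular momentum $j=s|v|\sin\vartheta+\alpha_1(\partial_\theta)$ is conserved. On the incoming leg it is a constant multiple of $y$. For $|j|\le1$, the polar angle swept out by a leg is
\[
\int_{5/2}^\infty\frac{w\,(j-c)}{s^2\sqrt{1-\sigma-(j-c)^2/s^2}}\,ds,\qquad c=\alpha_1(\partial_\theta).
\]
Its derivative in $j$ is $O(1)$. So the change of $\psi$ along a leg is a function of $j$ with derivative $O(1)$.

For $|J|\le\frac17$, the passage through the ring $\{\frac12\le r\le5\}$ is a map of $(\psi,J)$ which is $O(\epsilon)$-close to the identity in $C^1$. Thus, for $|j|\le\frac18$, the value of $J$ at $r=\frac12$ satisfies $dJ/dj=1+o(1)$. Rays with $|j|>\frac18$ miss the tip.

The rays with $\epsilon/2\le J\le\epsilon$ therefore form an interval of values of $j$. On this interval, the chain rule gives
\[
\frac{d\chi}{dj}=(1+o(1))\,\frac{|D'(J/\epsilon)|}\epsilon+O(1).
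\]
By convexity, $|D'(u)|\ge D(u)/(1-u)$. So \eqref{zero} shows that $d\chi/dj>0$ at every zero of $\chi$.

By \eqref{chi}, on this interval $\chi$ is represented by a continuous function with values in $(-\pi,\pi)$. It is negative at one end and positive at the other. Hence it has exactly one zero. This proves (ii), for every $\Lambda$ with $|\Lambda|\le\Lambda_0$.

\emph{Step 4: the loop.} Take $\Lambda=0$ for the moment, and consider the undeflected ray. In the half-plane $X>0$, its incoming and outgoing parts are graphs $Y_-(X)$ and $Y_+(X)$ over $[\frac14,4]$.

Near the tip they are straight lines at distance $2J$ from the apex, on opposite sides of it. By \eqref{zero} their slopes are $o(\epsilon)$ and $-\epsilon/2+o(\epsilon)$ respectively. They are traversed in opposite directions, so $Y_\pm''=\pm\epsilon\Psi''+o(\epsilon)$. It follows that
\[
Y_-(X)-Y_+(X)=4J+\tfrac12\epsilon X-2\epsilon\Psi(X)+o(\epsilon).
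\]
Since $0<J\le\epsilon$, this is positive at $X=1$ and negative at $X=2$. So the projected ray contains a loop $\mathcal C$ of bounded length. This loop winds once around the origin and does not wind around $\mathcal D$. Thus $\int_{\mathcal C}\alpha_3=1$.

The projected ray misses the support of $d\alpha_3$, so it remains a projected ray for every $\Lambda$. By \eqref{motion}, the change of $mz_1$ around the loop is
\[
\int_{\mathcal C}\sigma\,dt-\int_{\mathcal C}\alpha_2-\Lambda\epsilon^2 .
\]
Both integrals are $O(\epsilon^2)$; for the second, note that $Y_\pm'=O(\epsilon)$. The constants do not depend on $\Lambda_0$. So if $\Lambda_0$ was fixed large enough, we can choose $\Lambda$ to make the change zero. As $z'$ is constant, the ray then has a self-intersection in $\R^n$.

Finally, the distances of the two projected lines from the origin are $O(1)$. The ray spends a time at most $9R_2$ in $\{s\le2R_2\}$ if $R_2$ is large. It has $\dot z_1=m$ for $r\geq R_1$, and the change of $z_1$ in $\{r\le R_1\}$ is bounded independently of $R_2$. Choose $R_2$ large and rescale by $1/(2R_2)$. This gives (iii). \qed

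\section{A wire of finite length}

Let $\delta>0$ be small and put $\ell=\delta^{1/3}$. Fix a smooth function $\tau_0:\R^{n-2}\to[0,1]$, supported in $\{|z|<1\}$ and equal to $1$ on $\{|z|\le\frac12\}$. Scale a lens from Proposition \ref{lens} to radius $\delta$. The \emph{wire} is the metric given at $(x,y,z)$ by \eqref{KK} for the $\tau$-lens with $\tau=\tau_0(z/\ell)$.

The wire is Euclidean outside the convex set $Z=\{s\le\delta,\ |z|\le\ell\}$. So a geodesic meets $Z$ in at most one time interval. By \eqref{bounds}, wires are bi-Lipschitz to the Euclidean metric with a constant independent of $\eta$ and $\delta$.

\begin{lem}\label{wire}
There are $C,\eta_0>0$, depending only on $n$, $m$ and $C_0$, such that the following holds for $\eta<\eta_0$ and all sufficiently small $\delta$.
\begin{enumerate}[label=(\roman*)]
\item Suppose that a geodesic has $1-|p|^2=\kappa\ge4\eta$ at a point of $Z$. Then it spends a time at most $C\delta/\kappa$ in $Z$, and $p$ changes by at most $C\delta/(\kappa\ell)$.
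\item Every geodesic spends a time at most $C\ell$ in $Z$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $E=1-|p'|^2=|v|^2+\lambda^2\sigma_\tau$. Since $|\partial_\tau H|\le CE$, we have $|\dot p|\le CE/\ell$. The variation of $\tau$ and $p$ contributes $O(\delta/\ell)$ to $\dot F$. So Lemma \ref{escape} gives, in $Z$,
\begin{equation}\label{F}
|F|\le\delta,\qquad\dot F\ge\tfrac14|v|^2-\tfrac12\eta p_1^2-O(\delta/\ell).
\end{equation}
In (i), $p$ is almost constant on time intervals of length $20\delta/\kappa$, and there $\dot F\ge\kappa/10$. This proves (i).

For (ii), suppose that a geodesic stays in $Z$ during $[0,(A+3)\ell]$, where $A\ge1$. We have $|\dot E|\le CE/\ell$ and $\dot z'=p'$. So there is $e_0>0$, independent of $\eta$, such that if $E\le e_0$ at some time, then $z'$ moves by more than $2\ell$ in the next $3\ell$ units of time. Hence $E\ge e_0$ on $[0,A\ell]$. (For $n=3$ we simply have $E=1$.)

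By (i), $1-|p|^2<4\eta$ throughout. Hence $p_1^2\ge e_0/2$ on $[0,A\ell]$ if $\eta_0$ is small, and we may assume $p_1>0$. Integrating \eqref{F} shows that the time average of $|v|^2$ is at most $C\eta$. The second equation in \eqref{motion} still holds for the $\tau$-lens, and it gives $\dot z_1\ge C^{-1}p_1-C|v|$. For small $\eta_0$, the average of $\dot z_1$ is therefore bounded below by a positive constant. Since $|z_1|\le\ell$, this bounds $A$.
\end{proof}

\section{Concentrating the index at a point}

Let $\gamma$ be a nondegenerate simple closed geodesic, and let $\nu$ be a unit normal vector at $o=\gamma(0)$. Let $Y_\nu$ be the normal field with $Q_\gamma(Y_\nu,V)=\langle\nu,V(0)\rangle$ for all $V$. It is the periodic field which satisfies the Jacobi equation for $t\ne0$ and has $Y_\nu'(0^+)-Y_\nu'(0^-)=-\nu$. Put
\[
G(\nu)=\langle Y_\nu(0),\nu\rangle .
\]
The inequality $G(\nu)<0$ says that imposing the constraint $\langle V(0),\nu\rangle=0$ lowers the index.

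\begin{prop}\label{prepare}
Let $g$ be $b$-admissible and let $\gamma\in\Gamma(g)$ be simple. There are $b$-admissible metrics $g'$, arbitrarily $C^1$-close to $g$, with $\Gamma(g')\subset\Gamma(g)$, for which $\gamma$ is a nondegenerate closed geodesic and the following hold at some $o\in\gamma$ and unit normal $\nu_0$.
\begin{enumerate}[label=(\roman*)]
\item $g'$ is flat near $o$, and $G(\nu_0)<0$.
\item There are normal fields $V_1,\dots,V_b$ along $\gamma^2$, supported in disjoint arcs, with $Q_{\gamma^2}(V_k)<0$ and with $V_k\perp\nu_0$ at each passage through $o$.
\item The only prime closed geodesic through $o$ is $\gamma$, and there are only countably many geodesic loops at $o$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $Q=Q_\gamma$, and take $B$ and $V_k$ from (R1) and (R2). Cutting off $B$ near finitely many points changes $Q+B$ by an arbitrarily small form on $H^1$. So we may assume that $B$ vanishes near the points where $\gamma$ meets other members of $\Gamma(g)$.

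By (R1) there is a least $a_0\in(0,1)$ for which $Q+a_0B$ is degenerate. The form $\int\langle B\cdot,\cdot\rangle$ is positive definite on its kernel, since $Q$ is nondegenerate. Let $\phi_1,\phi_2,\dots$ be a basis of the kernel which is orthonormal for this form. Choose $o=\gamma(0)$ with $B\phi_1(0)\ne0$, and let $\nu_0$ be the unit vector in that direction. Then $\langle\phi_1(0),\nu_0\rangle>0$. Also $V_k\perp\nu_0$ at $o$, because $BV_k=0$.

Split $H^1$ into the kernel and its $B$-orthogonal complement. For the form $Q+aB$ this gives
\[
G(\nu_0)=\frac{\sum_k\langle\phi_k(0),\nu_0\rangle^2}{a-a_0}+O(1)\qquad(a\to a_0).
\]
Fix $a_1\in(0,a_0)$ for which this is negative. Now cut off $B$ in a very short arc around $o$. We retain (R1), the nondegeneracy of $Q+aB$ for $0\le a\le a_1$, and the inequality $G(\nu_0)<0$ for $Q+a_1B$.

We realize $Q+a_1B$ by a logarithmic cutoff. Let $r_i\to0$, and let $\kappa_i(u)$ be cutoff functions with
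\[
\kappa_i=1\ \text{on}\ [0,r_i^2],\qquad\kappa_i=0\ \text{on}\ [r_i,\infty),\qquad |u\kappa_i'|+|u^2\kappa_i''|\le C/|\log r_i| .
\]
In Fermi coordinates $(t,y)$ along $\gamma$, multiply $g$ by $1+a_1\kappa_i(|y|)\langle B(t)y,y\rangle$. In addition, on the ball of radius $2r_i$ about $o$, interpolate between $g$ and the Euclidean metric of normal coordinates by a radial cutoff at scale $r_i$. Call the result $g_i$. It is flat near $o$.

We have $g_i\to g$ in $C^1$, with bounded second derivatives. The curve $\gamma$ is still a geodesic; near $o$ this follows from the Gauss lemma. Its index forms converge to $Q+a_1B$. So for large $i$ it is nondegenerate and (i) and (ii) hold. It is also still $b$-reducible, with the field $(1-a_1)B$. Near the other members of $\Gamma(g)$ we have $g_i=g$.

Let $c_i$ be geodesic arcs of $g_i$ of bounded length. They subconverge in $C^1$ to a $g$-geodesic $c$.
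\begin{itemize}
\item If $c$ does not run along $\gamma$, it meets $\gamma$ at isolated times. Then the Jacobi operators of $c_i$ converge boundedly almost everywhere to that of $c$. So unstable arcs of $c$ give unstable arcs of $c_i$.
\item If $c$ runs along $\gamma$, then outside a shrinking set of times the Jacobi operator of $c_i$ is $\mathcal R-a_1\kappa_iB+o(1)$, and it is bounded everywhere. Since $BV_k=0$, the fields $V_k$ still give unstable arcs of $c_i$.
\end{itemize}
Hence (A1) holds for $g_i$ with a uniform constant. Moreover, closed $g_i$-geodesics which converge to a $b$-large closed geodesic, in particular to $\gamma^q$ with $q\ge2$, are eventually $b$-large.

So for large $i$, a $b$-small closed $g_i$-geodesic is either a $b$-small closed $g$-geodesic other than $\gamma$, or is $C^1$-close to $\gamma$. In the second case it is the graph of a function $y_i(t)$. Suppose that $\rho_i=\|y_i\|_{C^1}>0$ along a subsequence. The geodesic equation reads
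\[
y_i''+\mathcal Ry_i-a_1\kappa_i(|y_i|)By_i=o(\rho_i)\quad\text{in }L^1 .
\]
Thus $y_i/\rho_i$ subconverges in $C^1$ to some $Y\ne0$. Where $Y(t)\ne0$, we have $\kappa_i(|y_i(t)|)-\kappa_i(\rho_i)\to0$. So $Y$ is in the kernel of $Q+aB$, where $a=a_1\lim\kappa_i(\rho_i)\in[0,a_1]$ along a further subsequence. This is a contradiction.

Therefore $g_i$ is $b$-admissible and $\Gamma(g_i)\subset\Gamma(g)$. A final perturbation by Lemmas \ref{generic} and \ref{open} gives (iii).
\end{proof}

\section{Proof of Proposition \ref{step}}

By Proposition \ref{prepare}, we may assume that $g$ itself has the properties listed there. Identify a flat ball $U$ about $o$ with a ball in $\R^n$, and let $L_0$ be the oriented line containing $\gamma\cap U$.

Following geodesics once around $\gamma$ defines a local diffeomorphism $P$ of the space of oriented lines, with $P(L_0)=L_0$. It sends a line leaving $U$ to the next line entering $U$. Since $\gamma$ is nondegenerate, $1$ is not an eigenvalue of $dP$.

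\subsection{Placing the wire}
For $L$ near $L_0$, choose a rigid motion $\rho_L$ taking $L_0$ to $L$, smooth in $L$, with $\rho_{L_0}=\mathrm{id}$. By the implicit function theorem, for small $\mathbf t\in\R^n$ the equation
\begin{equation}\label{close}
L=P\big(\rho_L(L_0+\mathbf t)\big)
\end{equation}
has a solution $L$ at distance $O(|\mathbf t|)$ from $L_0$. It satisfies $|\rho_L(o)-o|\le C_1|\mathbf t|$, where $C_1$ depends only on $P$ and $\rho$. Fix $m$ as in Proposition \ref{lens}, so small that $10m+20C_1m<\frac12$.

For orthonormal vectors $\nu,\mu$ perpendicular to $\gamma'=\gamma'(0)$, put
\[
e_x=\sqrt{1-m^2}\,\gamma'-m\mu,\qquad e_y=\nu,\qquad e_{z_1}=m\gamma'+\sqrt{1-m^2}\,\mu .
\]
Complete these to an orthonormal frame, and let $\Pi=\operatorname{span}(e_x,e_y)$. Then $\gamma'$ is the direction of an incoming ray.

Let $\mathcal V$ be the set consisting of the initial and final velocities of the geodesic loops at $o$, and of their nonzero differences. It is countable. We choose $\nu$ close to $\nu_0$, and $\mu$, so that
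\begin{equation}\label{keller}
\mathcal V\cap\Pi=\mathcal V\cap\Pi^\perp=\emptyset .
\end{equation}
To see that this is possible, rotate the frame by the group $SO(n-1)$ fixing $\gamma'$. Neither $\Pi$ nor $\Pi^\perp$ contains a nonzero invariant subspace. So each element of $\mathcal V$ excludes only a proper analytic subset of the group. As $\nu$ is close to $\nu_0$, we have $G(\nu)<0$. After a slight rotation of the $V_k$ we may also assume that $V_k\perp\nu$ at $o$.

Take a wire with parameters $\eta$ and $\delta$, with its axes along this frame. Translate it so that the self-intersecting ray comes in along $L_0$. By Proposition \ref{lens}(iii), we can do this with the center of the wire within $10m\delta$ of $o$. The ray then leaves along $L_0+\mathbf t$ with $|\mathbf t|\le20m\delta$. Now move the wire by $\rho_L$, where $L$ solves \eqref{close}, and let $g_{\eta,\delta}$ be the resulting metric on $S^n$.

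For small $\delta$, the ray meets $Z$ only where $\tau=1$. By \eqref{close} it extends to a closed geodesic $\hat\gamma$ of $g_{\eta,\delta}$, which has a self-intersection. By the choice of $m$, the center of the wire is within $\delta/2$ of $o$.

\subsection{Uniqueness near $\gamma$}
Let $S$ send a line entering the wire to the line along which the geodesic leaves it.

\begin{lem}\label{unique}
There is a neighborhood $\mathcal N$ of $L_0$, independent of $\eta$, with the following property. For each small $\eta$ and all sufficiently small $\delta$, the line of $\hat\gamma$ is the only fixed point $L$ of $P\circ S$ with $L,S(L)\in\mathcal N$. It is a nondegenerate fixed point.
\end{lem}

\begin{proof}
Use the coordinates of the wire, and describe a line by $(y,\zeta,\phi,p)$. Here $\phi$ is the angle of its planar projection, and $y$ is the signed distance of this projection from the origin. The vector $\zeta$ is the value of $z$ at the point closest to the axis. We have $|y(L_0)|\le\delta/2$. Write
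\[
\Delta=S(L)-L=(\Delta y,\Delta\zeta,\chi,\Delta p).
\]
The equation $L=P(L+\Delta)$ can be solved as
\begin{equation}\label{M}
L=L_0+\mathcal M(\Delta),\qquad\mathcal M(0)=0 .
\end{equation}
The map $\mathcal M$ is smooth, uniformly in $\delta$, and $d\mathcal M(0)=(I-dP)^{-1}dP$ is invertible.

As $\delta\to0$, an infinitesimal deflection $\chi$ corresponds to the broken Jacobi field $-\sqrt{1-m^2}\,\chi Y_\nu$. So the coefficient $A$ of $\chi$ in the $y$-component of $d\mathcal M(0)$ tends to $-\sqrt{1-m^2}\,G(\nu)>0$. Thus
\begin{equation}\label{y}
y(L)=y(L_0)+A\chi+O(|\Delta y|+|\Delta\zeta|+|\Delta p|+\chi^2).
\end{equation}

Let $L$ be a fixed point. If $L$ missed the interior of $Z$, then $\Delta=0$ and $L=L_0$; but $L_0$ meets the interior of $Z$. So $|y(L)|<\delta$.

By Lemma \ref{wire}(i), $\Delta y$ and $\Delta\zeta$ are $O(\delta)$ and $\Delta p=O(\delta/\ell)$, uniformly in $\eta$. If $\mathcal N$ is small, \eqref{y} gives $\chi=O(\delta/\ell)$. Hence $L-L_0=O(\delta/\ell)=o(\ell)$. So the geodesic meets $Z$ only where $\tau=1$, and $\Delta p=0$. Using \eqref{y} again, $\Delta$ and $L-L_0$ are $O(\delta)$.

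Now fix $\eta$ and let $\delta\to0$. The quantities $\chi$, $\Delta y/\delta$ and $\Delta\zeta/\delta$ are fixed smooth functions of $(y/\delta,\phi,p)$. Since $\chi\to0$, Proposition \ref{lens}(ii) shows that every limit of $y(L)/\delta$ is $y_*$, $1$ or $-1$.

If the limit is $1$, then $\Delta y$ and $\Delta\zeta$ are $o(\delta)$, and $\chi\le0$ by \eqref{edge}. So \eqref{y} gives $y(L)\le\delta/2+o(\delta)$, a contradiction. The limit $-1$ is excluded in the same way. Hence $y(L)/\delta\to y_*$.

Suppose that along a sequence $\delta\to0$ there is a nonzero vector $W$ which is either the difference of two fixed points, or a null vector of $d(P\circ S)-I$ at a fixed point. Let $W_y$ be its $y$-component. Let $\dot\Delta$ be the corresponding difference or derivative of $\Delta$, and let $\dot\chi$ be its $\chi$-component. By \eqref{M},
\[
W=(d\mathcal M(0)+o(1))\dot\Delta ,
\]
so $|W|$ and $|\dot\Delta|$ are comparable. We also have
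\[
\dot\chi=(\chi'(y_*)+o(1))\,W_y/\delta+O(|W|),
\]
and the other components of $\dot\Delta$ are $O(|W_y|+\delta|W|)$.

Since $\chi'(y_*)\ne0$, it follows that $W_y=O(\delta|W|)$. So the other components of $\dot\Delta$ are $o(|W|)$. The $y$-component of the relation between $W$ and $\dot\Delta$ now gives $A\dot\chi=o(|W|)$. Thus $\dot\Delta=o(|W|)$, a contradiction.
\end{proof}

\subsection{The other geodesics}
Take $\eta_i\to0$, and then $\delta_i\to0$ so fast that Lemmas \ref{wire} and \ref{unique} apply. Put $g_i=g_{\eta_i,\delta_i}$. These metrics are uniformly bi-Lipschitz to $g$ and agree with it outside sets shrinking to $o$. So their distance functions and volumes converge to those of $g$.

By Lemma \ref{wire}(ii), geodesics of $g_i$ subconverge, uniformly on compact time intervals, to $g$-geodesics that may be broken at $o$. No closed geodesic of $g_i$ is contained in $U$.

Let $v_-$ and $v_+$ be the velocities of a limit before and after a passage through $o$. If $v_-\notin\Pi^\perp$, then Lemma \ref{wire}(i) gives $v_+-v_-\in\Pi$. In view of \eqref{keller}, we conclude:
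\begin{equation}\label{unbroken}
\text{a limit is never broken between two consecutive loops at }o .
\end{equation}

\begin{lem}\label{persist}
Suppose that geodesic arcs $c_i$ of $g_i$ converge to an arc of an iterate of $\gamma$ which contains the support of $V_k$ in its interior. Then, for large $i$, the corresponding arc of $c_i$ is unstable.
\end{lem}

\begin{proof}
By an $H^1$-small change, we can make $V_k$ constant near each passage through $o$, keeping $V_k\perp\nu$ there and not enlarging its supporting arc. By adding a multiple of $\gamma'$, we can make it a constant vector in $\Pi^\perp$ near these times. This does not change the second variation of length.

Extend it to a time-dependent vector field on $S^n$, which near these times is constant in a neighborhood of $o$. Rotate this constant vector slightly, so that it is tangent to the $z$-directions of the $i$-th wire. Vary $c_i(t)$ by the flow of the vector field at time $t$.

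Outside $Z$, the second variation of length converges to $Q(V_k)<0$. Inside $Z$, the variation is a translation in $z$, and the first two $z$-derivatives of the metric are $O(\ell^{-1})$ and $O(\ell^{-2})$. The time spent in $Z$ is $O(\delta)$ by Lemma \ref{wire}(i). So $Z$ contributes $O(\delta/\ell^2)\to0$.
\end{proof}

We next show that (A1) holds for $g_i$, for all large $i$, with a uniform constant. Otherwise there are arcs of $g_i$, along a subsequence, which are not unstable and whose lengths tend to infinity. Consider all complete limits of these arcs, with arbitrary shifts of the parameter.

By (A1) for $g$, each such limit passes through $o$ in every closed time interval of length $T$. By \eqref{unbroken} it is an unbroken geodesic. These limits form a nonempty compact invariant set of the geodesic flow of $g$. By Proposition \ref{prepare}(iii), this set is a union of countably many orbits.

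Take a minimal subset. By Baire's theorem one of its orbits contains a relatively open segment, and by recurrence this orbit is periodic. It passes through $o$, so it is $\gamma$. This contradicts Lemma \ref{persist}.

Therefore the $b$-small closed geodesics of $g_i$ have uniformly bounded length. Let $c_i$ be any sequence of them. By \eqref{unbroken}, it subconverges to a closed geodesic $c$ of $g$. There are three cases.
\begin{itemize}
\item If $c$ misses $o$, then $c_i$ is eventually a $b$-small closed geodesic of $g$, and it is different from $\gamma$.
\item If $c=\gamma^q$ with $q\ge2$, then $c_i$ is eventually $b$-large by Lemma \ref{persist} and the inequality $2|\gamma|>b$. So this case does not occur.
\item If $c=\gamma$, then eventually $c_i=\hat\gamma$ by Lemma \ref{unique}. This geodesic is nondegenerate and has a self-intersection.
\end{itemize}
By Proposition \ref{prepare}(iii) there is no other possibility. The metric is unchanged near the members of $\Gamma(g)$ other than $\gamma$. So for large $i$ the metric $g_i$ is $b$-admissible, and
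\[
\Gamma(g_i)\subset\big(\Gamma(g)\setminus\{\gamma\}\big)\cup\{\hat\gamma\}.
\]
This proves Proposition \ref{step}. \qed

\section{Proof of Theorem \ref{main}}

Start from a $3$-admissible ellipsoid very close to the round sphere, given by Lemma \ref{ellipsoid}. Given a $b$-admissible metric, finitely many applications of Proposition \ref{step} produce a $b$-admissible metric with no $b$-small simple closed geodesic. Lemma \ref{next} then produces a $(b+1)$-admissible metric.

After finitely many steps we reach a smooth metric $g$ and an integer $b>N$ such that every simple closed geodesic of $g$ is $b$-large. Each simple closed geodesic, and each of its iterates, then has length greater than $N$ and index greater than $N$. This proves (i) and (ii). At the $k$-th modification we can change the distance function and the volume by less than $2^{-k-1}\varepsilon$, which gives (iii). \qed

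\appendix
\section{A relative genericity lemma}

The following is a variant of the arguments of \cite{Ab,An}.

\begin{lem}\label{generic}
Let $K$ be a finite union of closed geodesics of $g$. There are arbitrarily $C^\infty$-small functions $u$, vanishing to infinite order on $K$, such that every prime closed geodesic of $e^{2u}g$ not contained in $K$ is nondegenerate.

Suppose in addition that $o$ lies on exactly one of these geodesics $\gamma$, and that $\gamma$ is simple. Then $u$ can be chosen to vanish on a fixed small ball about $o$, and so that $\gamma$ is the only prime closed geodesic of $e^{2u}g$ through $o$ and there are only countably many geodesic loops at $o$.
\end{lem}

\begin{proof}
In the second case, add a small closed convex ball about $o$ to $K$. Choose a dense sequence $u_k$ in $C_c^\infty(S^n\setminus K)$. Let $\mathcal B$ be the separable Banach space of sums $u=\sum a_ku_k$ with $\sum|a_k|\,\|u_k\|_{C^k}<\infty$.

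Call a geodesic arc of $e^{2u}g$ \emph{free} if it passes exactly once through some point outside $K$, at an interior time. This is an open condition. A variation $\dot u$ changes the arc by a normal field $Y$ with
\[
Y''+\mathcal RY=\nabla^\perp\dot u .
\]
For a free arc, the right side can approximate any normal field supported in a suitable short interval. So, with the initial vector fixed, the final values $(Y,Y')$ can be prescribed arbitrarily. Together with the variation of the length of the arc, this shows that the final unit vector depends submersively on $u$ and the length.

Hence the pairs consisting of $u$ and a free arc of each of the following kinds form a Banach manifold:
\begin{enumerate}[label=(\alph*)]
\item parametrized prime closed geodesics;
\item prime closed geodesics starting at $o$;
\item geodesic loops at $o$.
\end{enumerate}
The projections to $\mathcal B$ are Fredholm, of index $1$, $1-n$ and $0$ respectively. By the Sard--Smale theorem \cite{Sm} they have arbitrarily small common regular values $u$. For such $u$, the geodesics in (a) are nondegenerate, there are none in (b), and those in (c) are isolated and hence countable.

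Every prime closed geodesic not contained in $K$ is free, and so is every loop at $o$ which is not part of a closed geodesic. The remaining loops at $o$ are iterates of $\gamma$.
\end{proof}

\end{document}
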